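# Metric entropy and sample complexity of convex sets in Gaussian space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^n$ be an unknown convex set, to be estimated from i.i.d. standard Gaussian points labeled by membership in $K$. Klivans, O'Donnell and Servedio showed in 2008 that $\exp(O(\varepsilon^{-2}\sqrt n\log n))$ examples suffice for error $\varepsilon$, and that $\exp(\Omega(\sqrt n))$ examples are necessary for a small constant error. We close this gap. The class of all convex sets has Gaussian metric entropy at most $\exp(C\sqrt n/\varepsilon^2)$. Hence, for every small fixed $\varepsilon$, the sample complexity is $2^{\Theta(\sqrt n)}$, also with arbitrary label noise and convex output. The proof combines a dimension reduction theorem for smooth functions that locally have low rank with a method of coding a function through its rows and columns.

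## 1. Introduction

This paper concerns the number of observations needed to recover a convex set in high dimension. Let $\gamma$ be the standard Gaussian measure. We observe independent copies of a pair $(X,Y)\in\mathbb R^n\times\{0,1\}$ with $X\sim\gamma$. In the noiseless problem, $Y=1_K(X)$ for a convex set $K$, and one seeks $\hat K$ with $\gamma(\hat K\triangle K)\le\varepsilon$. In the agnostic problem the labels are arbitrary, and $\hat K$ should predict $Y$ within $\varepsilon$ of the best convex set. Both problems are controlled by the metric entropy $\mathbb H_n(\varepsilon)$. This is the logarithm of the size of a smallest $\varepsilon$-net in the class of convex subsets of $\mathbb R^n$, with distance $\gamma(K\triangle K')$.

The following notation will be used. The letter $C$ stands for absolute constants. Expectations, the norm $\|\cdot\|$ and the inner product of functions are taken with respect to $\gamma$, in whatever dimension is relevant. The Schatten norms are $\|\cdot\|_p$, and $\|\cdot\|_\infty$ is the operator norm. A function with values in $\mathbb R^d$ is also regarded as a Hilbert–Schmidt operator from $L_2(\gamma)$ to $\mathbb R^d$.

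We write $P_{\le k}$ for the projection onto polynomials of degree at most $k$, and $P_{>k}=I-P_{\le k}$. The number operator is $\mathcal N=-\Delta+\langle x,\nabla\rangle$. For a subspace $V$, the operators $\nabla_V$ and $\mathcal N_V$ act in the directions of $V$, so that $\|\nabla_Vg\|^2=\langle g,\mathcal N_Vg\rangle$. The orthogonal projection onto $V$ is $\Pi_V$, and $E_V$ is conditional expectation given $\Pi_Vx$. Finally,
$$\operatorname{Ent}(g^2):=\mathbb E\,g^2\log\frac{g^2}{\|g\|^2},\qquad g_y(x):=g\Big(\frac{x+y}{\sqrt2}\Big).$$

We use Sudakov's minoration and the following standard inequalities [3, 15], in which $p\ge2$ and $h\ge0$:
$$\|g-E_Vg\|\le\|\nabla_{V^\perp}g\|,\qquad \|P_{\le k}g\|_{L_p}\le(p-1)^{k/2}\|g\|,\tag{1.1}$$
$$\operatorname{Ent}(g^2)\le2\|\nabla g\|^2,\qquad \mathbb E\,g^2\log h\le\operatorname{Ent}(g^2)+\|g\|^2\log\mathbb Eh.\tag{1.2}$$
We also use Ball's theorem [1]. If $K\subset\mathbb R^n$ is convex and $B$ is the unit ball, then
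$$\gamma((K+hB)\setminus K)\le4n^{1/4}h,\qquad h>0.\tag{1.3}$$

The basic result on our problem is due to Klivans, O'Donnell and Servedio [17]. Its lower bound builds on a construction of Nazarov [21].

**Theorem 1** ([17]). *For $n\ge2$, the noiseless problem can be solved with probability $2/3$ from $\exp(C\varepsilon^{-2}\sqrt n\log n)$ examples. There is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and large $n$, every method needs $\exp(\sqrt n/C)$ examples.*

Chen, Freilich, Servedio and Sun [6] obtained the same upper bound with convex output. Pesenti, Slot and Wiedmer [22] improved the dependence on $\varepsilon$ in the agnostic case. The factor $\log n$ in the exponent has remained; see the recent accounts in [12, 18]. It comes from the dimension of the space of polynomials of degree about $\sqrt n$, on which these methods rely. Known approximations by polytopes use $(n/\varepsilon)^{O(n)}$ facets [9], or require bounded geometric width [7, 20].

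We prove that
$$\mathbb H_n(\varepsilon)\le\exp\big(C\sqrt n/\varepsilon^2\big).\tag{1.4}$$
Thus the lower bound of Theorem 1 has the right order in the exponent.

To describe the argument, take $t\asymp\sqrt n/\varepsilon^2$ and write the Gaussian vector as a sum of $t$ independent increments. When all but two increments are fixed, a smoothed indicator of a convex set becomes a kernel of essentially bounded degree and bounded rank (Section 2). Any function with this property depends mostly on $e^{O(t)}$ directions (Section 3).

Next, split the increments into two halves and regard the function as a matrix. Its description length is essentially the product of those of a row and a column (Section 4). Before each halving we reduce the dimension. The cost of naming the subspace is added to the description length rather than multiplied into it. The part of the function lost in the reduction is coded separately, and uniform convexity bounds the total cost of these losses (Section 5).

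The result concerns sample size. We make no claim about running time, or about optimality of the power of $\varepsilon$ in (1.4).

## 2. Low rank kernels associated with convex sets

This section introduces the functional that carries the induction and bounds it for convex sets. Fix an integer $t\ge2$. For a function $g$ on $\mathbb R^N$, put
$$\tilde g(x_1,\dots,x_t):=g\big(t^{-1/2}(x_1+\dots+x_t)\big),\qquad z:=(x_3,\dots,x_t).$$
The operators $\mathcal N_i$ and $P^{(i)}_{>k}$ act in the variable $x_i$. Note that $\widetilde{\mathcal Ng}=\sum_i\mathcal N_i\tilde g$. Let $M_g=M_g(z)$ be the random integral operator on $L_2(\gamma)$ with kernel $\tilde g(\cdot,\cdot,z)$.

For a Hilbert–Schmidt operator $M$ and $a\ge0$, define
$$r_a(M):=\inf_{\operatorname{rank}M'\le e^a}\|M-M'\|_2,\qquad \kappa_a(M):=\inf_{M'}\big\{\|M-M'\|_2^2+e^{-a/2}\|M'\|_{4/3}^2\big\}.$$
Smoothness and rank are measured together by the squared norm
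$$U_t(g):=\|(1+\mathcal N_1)^{16}\tilde g\|^2+\sum_{a=1}^\infty a^{31}\,\mathbb E\kappa_a(M_g).$$
Its value does not change if $g$ is regarded as a function of additional variables on which it does not depend.

**Proposition 1.**

(i) *For $a\ge1$ and $0\le j\le16$,*
$$\mathbb Er_a^2(M_g)+\|P^{(1)}_{>a}\tilde g\|^2\le Ca^{-32}U_t(g),\qquad\|\mathcal N^jg\|^2\le t^{2j}U_t(g).$$

(ii) $U_t(g)\le C\big(\|g\|^2+\|\mathcal N_1^{16}\tilde g\|^2+\sup_{a\ge1}a^{33}\,\mathbb Er_a^2(M_g)\big)$.

(iii) *If $t\ge4$ is even, then $\mathbb E_yU_{t/2}(g_y)=U_t(g)$.*

(iv) *If $P=e^{-\sigma\mathcal N_V}$ with $\sigma>0$, or $P=E_V$, then*
$$U_t(g)\ge U_t\Big(\frac{g+Pg}2\Big)+\frac13U_t\Big(\frac{g-Pg}2\Big).$$
*In particular, $U_t(g)\ge U_t(E_Vg)+\frac1{12}U_t(g-E_Vg)$.*

*Proof.* In terms of singular values one checks that $r_a(M')\le e^{-a/4}\|M'\|_{4/3}$ and $\|M'\|_{4/3}\le(\operatorname{rank}M')^{1/4}\|M'\|_2$. Hence
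$$\tfrac12r_a^2(M)\le\kappa_a(M)\le r_{a/2}^2(M)+e^{-a/4}\|M\|_2^2.$$
Since $\kappa_a$ decreases in $a$, this gives (ii) and the first bound in (i). The second bound follows from $(\sum_i\mathcal N_i)^{2j}\le t^{2j-1}\sum_i\mathcal N_i^{2j}$. Part (iii) is obtained by conditioning on the last $t/2$ variables.

For (iv), note that $\widetilde{Pg}=P^{\otimes t}\tilde g$. Thus $M_{Pg}(z)=\mathbb E[PM_g(z')P\mid z]$ for a suitable standard Gaussian $z'$. As $\kappa_a$ is convex and $\kappa_a(PMP)\le\kappa_a(M)$, we get $U_t(Pg)\le U_t(g)$.

The inequality of Ball, Carlen and Lieb [2] states that
$$\tfrac12\big(\|M+M'\|_{4/3}^2+\|M-M'\|_{4/3}^2\big)\ge\|M\|_{4/3}^2+\tfrac13\|M'\|_{4/3}^2.$$
The same inequality holds for Hilbert norms. It passes to $\kappa_a$ by taking the half sum and half difference of near minimizers, and therefore to $U_t$. This proves the first claim of (iv). For the second, use $U_t((g+E_Vg)/2)\ge U_t(E_Vg)$. ∎

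**Theorem 2.** *Let $n^{-1/4}\le\varepsilon\le1/2$ and $t\ge\sqrt n/\varepsilon^2$. To every convex $K\subset\mathbb R^n$ one can assign a function $g_K$ with values in $[0,1]$ so that*
$$\|g_K-1_K\|^2\le C\varepsilon,\qquad U_t(g_K-g_{K'})\le C\big(\|g_K-g_{K'}\|^2+\varepsilon\big)$$
*for all convex $K,K'$.*

*Remark.* The proof measures the set of gradients of a function by its Gaussian width, as in Eldan [10].

*Proof of Theorem 2.* We need a consequence of the usual level-$k$ inequality.

**Lemma 1.** *Let $f_1,\dots,f_J$ be unit vectors of $L_2(\gamma)$ with disjoint supports, and let $v\in\operatorname{span}\{f_j\}\otimes\mathbb R^d$. Then*
$$\|P_{\le k}v\|_1\le e(1+\log J)^{k/2}\|v\|.$$

*Proof.* Let $p=2+\log J$. By the dual form of (1.1) and Hölder's inequality,
$$\sum_j\|P_{\le k}f_j\|^2\le(p-1)^k\sum_j\gamma(\operatorname{supp}f_j)^{1-2/p}\le(p-1)^kJ^{2/p}\le e^2(p-1)^k.$$
The left side is the squared Hilbert–Schmidt norm of $P_{\le k}$ restricted to the span. Now use $\|MM'\|_1\le\|M\|_2\|M'\|_2$. ∎

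If $\gamma(K)<\varepsilon$, set $g_K=0$. Otherwise we may take $K$ closed. Let $x_0$ be its point nearest to the origin. By the Poincaré inequality, $\gamma(K)(\mathbb E\operatorname{dist}(x,K))^2\le1$. Together with Jensen's inequality this gives
$$|x_0|\le\mathbb E\operatorname{dist}(x,K)\le n^{1/4}.$$

Put $s:=\varepsilon t$, so that $s\ge\sqrt n/\varepsilon$ and $s\ge n^{1/4}\sqrt t$. Let $|\cdot|_A$ be the gauge of $A:=s^{-1}(K-x_0)+t^{-1/2}B$, and set
$$\psi(x):=\inf_{y\in K}|x-y|_A,\qquad\varphi:=(1-\psi)_+,\qquad g_K:=e^{-\mathcal N/t}\varphi.$$
The function $\psi$ is convex and $\sqrt t$-Lipschitz. Almost everywhere,
$$\langle\nabla\psi(x),x-x_0\rangle\le|x-x_0|_A\le s+\psi(x).$$
Thus $\varphi=1-\psi_1+\psi_2$, where $\psi_1=\psi$ and $\psi_2=(\psi-1)_+$ are convex, $\sqrt t$-Lipschitz, and satisfy
$$\mathbb E\langle x,\nabla\psi_j\rangle\le s+\mathbb E\psi+\sqrt t\,|x_0|\le3\varepsilon t.\tag{2.1}$$

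The set $K+A$ is obtained by dilating $K$ about $x_0$ by the factor $1+1/s$ and then adding $t^{-1/2}B$. By Pinsker's inequality, the dilation changes the measure by at most $C(\sqrt n+|x_0|)/s\le C\varepsilon$. By (1.3), the enlargement changes it by at most $4\varepsilon$. Hence
$$\|\varphi-1_K\|^2\le C\varepsilon,\qquad\|\nabla\varphi\|^2\le C\varepsilon t.$$
Since $\|g_K-\varphi\|^2\le\|\nabla\varphi\|^2/t$, the first assertion follows.

If $h$ is a unit vector in the $k$th Wiener chaos, the spectral measure of $\mathcal N_1$ at $\tilde h$ is binomial with parameters $k$ and $1/t$. Its moment of order $2j$ is at most $C(k/t)(1+k/t)^{2j-1}$ for $1\le j\le50$. Consequently,
$$\|\mathcal N_1^j\tilde g_K\|^2\le C\|\nabla\varphi\|^2/t\le C\varepsilon,\qquad1\le j\le50.\tag{2.2}$$

We turn to the rank. Fix $z$ and $j\in\{1,2\}$. Let $f$ be the function
$$x\mapsto(e^{-\mathcal N/t}\psi_j)\big(\sqrt{2/t}\,x+t^{-1/2}(x_3+\dots+x_t)\big)$$
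minus its mean. It is smooth, convex and $\sqrt2$-Lipschitz. Put $\omega_j:=\mathbb E_x\langle x,\nabla f\rangle=\mathbb E_x\Delta f$. By (2.1),
$$\mathbb E_z\omega_j=(2/t)e^{-2/t}\,\mathbb E\langle x,\nabla\psi_j\rangle\le6\varepsilon.$$

Let $f^*$ be the Legendre transform of $f$. Since $\mathbb Ef=0$, Fenchel's inequality and its case of equality give
$$f^*\ge0,\qquad\mathbb Ef^*(\nabla f)=\omega_j,\qquad\mathbb E\sup_{f^*(v)\le b}\langle v,x\rangle\le b.$$
Let $\bar v$ minimize $f^*$. Applying the last bound to the pair $\{v,\bar v\}$ shows that $|v-\bar v|\le3\min(1,f^*(v))$ wherever $f^*(v)$ is finite.

Let $k\ge1$ be an integer and $\delta=k^{-100}$. By Sudakov's minoration, the set $\{f^*\le1/\delta\}$ has a $\delta$-net of size $\exp(C\delta^{-4})$. Define $\hat v(x)$ to be a point of this net nearest to $\nabla f(x)$ when $\delta<f^*(\nabla f(x))\le1/\delta$, and $\bar v$ otherwise. In every case $|\nabla f-\hat v|^2\le9\delta f^*(\nabla f)$. Therefore
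$$\|\nabla f-\hat v\|^2\le9\delta\omega_j,\qquad\|\hat v-\bar v\|^2\le36\omega_j.$$

Lemma 1 yields $\|P_{\le k}(\hat v-\bar v)\|_1^2\le(C\delta^{-4})^k\omega_j$. Let $V_j$ be spanned by $\bar v$ and the leading $\lceil(C\delta^{-4})^k/\delta\rceil$ singular vectors in $\mathbb R^n$ of this operator. Then
$$\|P_{\le k}\nabla_{V_j^\perp}f\|^2\le C\delta\omega_j.$$

The kernel of $M_{g_K}(z)$ has the form $G((x_1+x_2)/\sqrt2)$, where $G$ is, up to a constant, the difference of the two functions $f$. With $V=V_1+V_2$, the last bound, (1.1) and (2.2) give
$$\mathbb E_z\|G-E_VP_{\le k}G\|^2\le C\delta\,\mathbb E_z(\omega_1+\omega_2)+k^{-100}\|(\mathcal N_1+\mathcal N_2)^{50}\tilde g_K\|^2\le C\varepsilon k^{-100}.$$
The kernel defined by $E_VP_{\le k}G$ has rank at most $(1+\dim V)^k\le\exp(Ck^3)$. Also $\mathbb E_z\operatorname{Var}G\le C\varepsilon$ by (2.2). Hence
$$\mathbb Er_a^2(M_{g_K})\le C\varepsilon(1+a)^{-33},\qquad a\ge0.$$
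Since $r_a(M-M')\le r_{a-1}(M)+r_{a-1}(M')$, the second assertion follows from (2.2) and Proposition 1(ii). ∎

## 3. Dimension reduction

Convexity of $K$ plays no further role. We now show that control of $U_t$ forces a function to depend mostly on $e^{O(t)}$ directions.

**Theorem 3.** *Let $t\ge2$ and $N\ge1$ be integers, and let $L\ge1$. There is a family $\mathcal V$ of subspaces of $\mathbb R^N$, each of dimension at most $e^{Lt/4}$, with $\log|\mathcal V|\le CLtNe^{Lt/4}$ and the following property. Whenever $U_t(g)<\infty$, there is $V\in\mathcal V$ such that $u:=g-E_Vg$ satisfies*
$$\|u\|^2\le C_*L^{-4}\big(U_t(u)+t^{-4}U_t(g)\big).\tag{3.1}$$
*Here $C_*$ is an absolute constant.*

*Remarks.* (1) This is a rotation invariant relative of Friedgut's junta theorem [11]. Analogues of that theorem for convex sets are discussed in [8]. It is essential for Section 5 that the main term in (3.1) involves $U_t(u)$ rather than $U_t(g)$.

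(2) The proof uses the Gaussian rotation of Maurey and Pisier [24], and the row and column splitting familiar from the noncommutative Khintchine inequality [19]. The use of uniform convexity in place of orthogonality goes back to Pisier [23]; for semigroups, see [14].

*Proof of Theorem 3.* The main step is a lower bound on the largest eigenvalue of a gradient covariance.

**Lemma 2.** *Let $H\subset\mathbb R^N$ be a subspace, $0<\sigma\le1$ and $\Lambda\ge1$. Suppose that $f$ and $w:=\sqrt\sigma\,\nabla_Hf$ satisfy*
$$\|w\|=1,\qquad\|(1+\sigma\mathcal N_H)f\|^2\le C_0,\qquad U_t(f)\le C_0\Lambda.$$
*Then $\|\mathbb Eww^{\mathsf T}\|_\infty\ge\exp(-Ct\Lambda^{1/8})$, with $C$ depending only on $C_0$.*

*Proof.* Put $W:=\tilde w$. With all variables except $x_i$ fixed, $W$ is an operator $W^{(i)}$ from $L_2(\gamma)$ to $H$. Let $\tau(b):=\mathbb Er_b^2(W^{(1)})$. We will show that
$$\tau(b)\le C\Lambda^{1/8}b^{-2},\qquad b\ge10.\tag{3.2}$$
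Fix $a\ge1$, and set $\eta:=\Lambda a^{-32}$, $k:=e^{5a}$ and $\lambda:=e^{-5a^2}$.

*Step 1: Gaussian combinations have low rank.* Let $Z$ be an independent standard Gaussian vector in $H$, and put
$$f^\theta(x,Z):=f(\Pi_{H^\perp}x+\cos\theta\,\Pi_Hx+\sin\theta\,Z).$$
This is an orbit of a unitary group. Its derivative at $0$ is $\langle\nabla_Hf,Z\rangle$. Its second derivative has squared norm $2\|\nabla_H^2f\|^2+\|\mathcal N_Hf\|^2\le3\|\mathcal N_Hf\|^2$. For $\theta=\delta\sqrt\sigma$, Taylor's formula therefore gives
$$\|\delta^{-1}(f^\theta-f)-\langle w,Z\rangle\|\le C\delta.$$

By Proposition 1(i), $\tilde f$ has an approximation with squared error $C\eta$ whose kernel in $(x_1,x_2)$ has rank at most $e^a$ for every $z$. Write $Z=t^{-1/2}\sum Z_i$ with independent Gaussian $Z_i$, and rotate each pair $(x_i,Z_i)$ as above. This substitution preserves the mean squared error and, for fixed $Z_1,\dots,Z_t$ and $z$, the rank bound. Thus $\mathbb Er_a^2(M_{f^\theta(\cdot,Z)})\le C\eta$. Choosing $\delta=\eta^{1/4}$, we obtain
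$$\mathbb Er_{a+1}^2(M_{\langle w,Z\rangle})\le C(\delta^2+\delta^{-2}\eta)\le C\eta^{1/2}.\tag{3.3}$$

*Step 2: splitting the kernel.* Fix $z$. Let $W_l$ be the operators whose kernels in $(x_1,x_2)$ are the coordinates of $W$, and let $\rho^2:=\sum_l\|W_l\|_2^2$. Let $Q_1$ and $Q_2$ project onto the leading $\lfloor k\rfloor$ eigenvectors of $\sum W_lW_l^*$ and $\sum W_l^*W_l$. They act in $x_1$ and $x_2$, respectively. Put $W':=(I-Q_1)(I-Q_2)W$.

Both $\sum W'_lW_l'^*$ and $\sum W_l'^*W'_l$ have trace at most $\rho^2$ and operator norm at most $\rho^2/k$. Write $W_Z:=\sum Z_lW_l$, and define $W'_Z$ similarly. Each of the three Wick pairings in $\mathbb E_Z\|W'_Z\|_4^4$ is at most $\rho^4/k$; for the crossing pairing use Cauchy–Schwarz.

Split $W_Z$ into its best approximation of rank at most $e^{a+1}$ and a remainder. Hölder's inequality gives, conditionally on $z$,
$$\|W'\|^2=\mathbb E_Z\langle W'_Z,W_Z\rangle\le(3e^{a+1}/k)^{1/4}\rho^2+\|W'\|\big(\mathbb E_Zr_{a+1}^2(W_Z)\big)^{1/2}.$$
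Solving this inequality and averaging over $z$ with the help of (3.3), we get
$$\|W'\|^2\le C\eta^{1/2}.\tag{3.4}$$

We also need a degree bound. For each $i$, the vector $W$ is $\sqrt{\sigma t}$ times the $H$-gradient of $\tilde f$ in $x_i$. Integrating by parts in $x_i$ and averaging over $i\ge2$ gives
$$\|P^{(1)}_{>a}W\|^2\le2\sigma\big\langle P^{(1)}_{>a}\tilde f,\widetilde{\mathcal N_Hf}\big\rangle\le C\eta^{1/2}.\tag{3.5}$$

*Step 3: the parts of high rank are almost orthogonal.* Let $\pi$ replace each singular value $s$ of an operator by $\min(s,\lambda)$. This is the metric projection, in Hilbert–Schmidt norm, onto $\{\|M\|_\infty\le\lambda\}$. It is therefore a contraction, and
$$\|\pi(M+R)-\pi(M)\|_2^2\le\langle\pi(M+R)-\pi(M),R\rangle\le2\lambda\|R\|_1.\tag{3.6}$$
Let $v_i$ be the $H$-valued function of $x_1,\dots,x_t$ that corresponds to $\|W^{(i)}\|_2\,\pi(W^{(i)}/\|W^{(i)}\|_2)$, with $0/0=0$. We claim that
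$$\langle v_1,v_2\rangle\le C\eta^{1/4}.\tag{3.7}$$

Fix $z$ again, and let $\varrho(x_1):=\|W(x_1,\cdot)\|$. Decompose
$$W=Q_2W+Q_1(I-Q_2)W+W'.$$
For fixed $x_1$, the first term has nuclear norm at most $\sqrt k\,\varrho(x_1)$. The second term lies in a space $S$ of dimension at most $k$ that does not depend on $x_1$. The orthogonal projection of $(I-Q_2)W(x_1,\cdot)$ onto $S$ has norm at most $\varrho(x_1)$ and error at most $\|W'(x_1,\cdot)\|$.

Divide this projection by $\varrho(x_1)$ and round it to a point $s(x_1)$ of an $e^{-a}$-net of the unit ball of $S$. The size $J$ of the net can be chosen so that $1+\log J\le e^{7a}$. Put $\hat v(x_1,\cdot):=\varrho(x_1)\pi(s(x_1))$. After averaging over all variables, $\|\hat v\|\le1$, and (3.4) and (3.6) give
$$\|v_2-\hat v\|\le(2\lambda\sqrt k)^{1/2}+e^{-a}+\|W'\|\le C\eta^{1/4}.$$

Now fix $x_2$ and $z$. Then $\hat v$ is a vector valued combination of $J$ disjointly supported functions of $x_1$, while $v_1$ has operator norm at most $\lambda\|W^{(1)}\|_2$. Lemma 1 and trace duality give, after averaging,
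$$\langle v_1,P^{(1)}_{\le a}\hat v\rangle\le\lambda e^{1+7a^2/2}\le Ce^{-a}.$$
Moreover, $v_1$ is obtained from $W^{(1)}$ by applying a contraction of $H$. Hence $\|P^{(1)}_{>a}v_1\|\le C\eta^{1/4}$ by (3.5). These three bounds prove (3.7).

By symmetry, $\mu:=\langle W,v_i\rangle$ does not depend on $i$, and (3.7) holds for every pair of distinct indices. Also $\mu\ge\|v_i\|^2$. Thus
$$t^2\mu^2\le\Big\|\sum_iv_i\Big\|^2\le t\mu+Ct^2\eta^{1/4}.$$
At most $\lambda^{-2}$ singular values are changed in forming $v_1$, so $\mu\ge\tau(10a^2)$. It follows that
$$\tau(b)\le t^{-1}+C\Lambda^{1/8}b^{-2},\qquad b\ge10.\tag{3.8}$$

To remove the term $t^{-1}$, let $Q=Q(z)$ act in $x_1$ and project onto the leading $\lfloor e^b\rfloor$ singular vectors of $M_f(z)$. For fixed $x_2$ and $z$, the operator $QW$ has rank at most $e^b$. Integration by parts in $x_2$ and Proposition 1(i) give
$$\tau(b)\le\|(I-Q)W\|^2\le t\,\|(I-Q)\tilde f\|\,\|\mathcal N_2\tilde f\|\le Ct\Lambda b^{-16}.$$
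Since $\min(t^{-1},t\Lambda b^{-16})\le\min(1,\Lambda^{1/2}b^{-8})\le\Lambda^{1/8}b^{-2}$, this and (3.8) prove (3.2).

*Step 4: summing over the increments.* For a random positive semidefinite matrix $R$, let
$$\mathcal H(R):=\mathbb E\operatorname{tr}(R\log R)-\operatorname{tr}(\mathbb ER\log\mathbb ER).$$
Suppose $R$ is a function of independent variables $x_1,\dots,x_t$, with $R$ and $R\log R$ integrable. Subadditivity of matrix entropy [5] states that $\mathcal H(R)\le\sum_i\mathbb E\mathcal H_i(R)$, where $\mathcal H_i$ integrates in $x_i$ only.

Take $R=WW^{\mathsf T}$. As $\mathbb E|W|^2=1$, we have $\mathcal H(R)\ge-\log\|\mathbb Eww^{\mathsf T}\|_\infty$. If $s_1\ge s_2\ge\cdots$ are the singular values of $W^{(i)}$, then (1.2) and Gibbs' inequality give
$$\mathcal H_i(R)=\operatorname{Ent}_{x_i}(|W|^2)+\sum_js_j^2\log\frac{\|W^{(i)}\|_2^2}{s_j^2}\le2\,\mathbb E_{x_i}|\nabla_{x_i}W|^2+\sum_js_j^2\log(2j^2).$$
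Therefore
$$-\log\|\mathbb Eww^{\mathsf T}\|_\infty\le2\|\nabla w\|^2+t\Big(1+2\sum_{b=0}^\infty\tau(b)\Big).$$
The sum is at most $C\Lambda^{1/8}$, by (3.2) and $\tau\le1$. Finally,
$$\|\nabla w\|^2\le\|\sigma\mathcal N_Hf\|\,\|\mathcal Nf\|\le C\|f\|^{15/16}\|\mathcal N^{16}f\|^{1/16}\le Ct\Lambda^{1/32}.$$
By (1.2), this also ensures the required integrability. ∎

We return to the theorem. Let $d:=\min(N,\lfloor e^{Lt/4}\rfloor)$. Take for $\mathcal V$ an $e^{-Lt}$-net of the $d$-dimensional subspaces, in the operator norm of their projections. The usual volume estimate gives the stated size.

The matrix $\mathbb E\nabla g\nabla g^{\mathsf T}$ has trace at most $tU_t(g)$. Choose $V\in\mathcal V$ nearest to its leading $d$-dimensional eigenspace, and put $H:=V^\perp$. For every unit vector $\theta\in H$,
$$\|\partial_\theta u\|^2=\|\partial_\theta g\|^2\le2te^{-Lt/4}U_t(g).\tag{3.9}$$
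By homogeneity, assume $\|u\|=1$, and put $\Lambda:=U_t(u)\ge1$. If $U_t(g)>(Lt)^4$, then (3.1) is immediate. So assume $U_t(g)\le(Lt)^4$.

Choose an integer $i_*\ge0$ with $2^{-i_*/2}\|\mathcal N_Hu\|\le1/2$. For $0\le i\le i_*$, define
$$\sigma_i:=2^{(i-i_*)/2},\qquad u_0:=u,\qquad u_{i+1}:=\tfrac12(I+e^{-\sigma_i\mathcal N_H})u_i,\qquad f_i:=u_i-u_{i+1}.$$
By Proposition 1(iv), $\sum_iU_t(f_i)\le3\Lambda$. We have $f_i=\chi_i(\mathcal N_H)u$, where
$$\chi_i(k)=\frac{1-e^{-\sigma_ik}}2\prod_{j<i}\frac{1+e^{-\sigma_jk}}2.$$

Clearly $\chi_i(k)\le\min(1,\sigma_ik)$. If $i_0$ is the first index with $\sigma_{i_0}k>1$, then $\chi_i(k)\le C2^{i_0-i}$ for $i\ge i_0$. Hence
$$\sum_i(1+\sigma_ik)^2\chi_i(k)^2\le C(1+\sigma_0^2k^2).$$
On the other hand, each $k\in[1,1/\sigma_0]$ has an index $i$ with $\sigma_ik\in[1,\sqrt2]$, and there $\chi_i(k)\ge1/C$. Since $E_Vu=0$, Chebyshev's inequality shows that $u$ has $\mathcal N_H$-spectral mass at least $3/4$ in $[1,1/\sigma_0]$. Thus
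$$\sum_i\Big(\frac{U_t(f_i)}\Lambda+\|(1+\sigma_i\mathcal N_H)f_i\|^2+\sigma_i\Big)\le C\sum_i\sigma_i\|\nabla_Hf_i\|^2.$$

Choose an index $i$ for which the corresponding inequality between the summands holds. Rescale $f_i$ so that $w=\sqrt{\sigma_i}\nabla_Hf_i$ has norm one. Lemma 2 then applies with an absolute $C_0$.

Before rescaling, $\|\nabla_Hf_i\|\ge1/C$ and $\|\partial_\theta f_i\|\le\|\partial_\theta u\|$ for $\theta\in H$. Hence (3.9) and Lemma 2 give
$$\exp(-Ct\Lambda^{1/8})\le\|\mathbb Eww^{\mathsf T}\|_\infty\le C(Lt)^5e^{-Lt/4}.$$
It follows that $L\le C\Lambda^{1/8}$. In particular $L^4\le C\Lambda$, which proves (3.1). ∎

## 4. Coding a function through its rows and columns

The aim of this section is to build approximations to $g$ from approximations to the functions $g_y$.

A *code* in dimension $N$ is a sequence $\mathcal C=(\mathcal C_a)_{a=0}^\infty$, where $\mathcal C_a$ is a nonempty union of at most $\exp(e^a)$ subspaces of $L_2(\mathbb R^N,\gamma)$, each of dimension at most $e^a$. A code may be random, but it is chosen independently of the function to be approximated. Put
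$$D_m(g;\mathcal C):=\mathbb E\sum_{a\ge m}\operatorname{dist}^2(g,\mathcal C_a),\qquad\mathcal E_m(g;\mathcal C):=D_m(g;\mathcal C)+\operatorname{Ent}(g^2).$$

We will construct sets $\mathcal C_a$, $a\ge m$, that obey the size bounds only with $Ae^a$ in place of $e^a$. Shifting the index by $\lceil\log A\rceil$ and filling the earlier levels with $\{0\}$ makes them a code. This adds at most $\lceil\log A\rceil\|g\|^2$ to $D_m$.

**Theorem 4.** *Let $m\ge1$ and $T\ge\max(m,2)$ be integers, and let $N\le e^m$. For every code $\mathcal C$ in dimension $N$ there is a code $\mathcal C'$ in dimension $N$ such that, for all $g$ in the domain of $\mathcal N$,*
$$\mathcal E_{2m}(g;\mathcal C')\le2\,\mathbb E_y\mathcal E_m(g_y;\mathcal C)+C\|g\|^2\log T+\frac{Cm^2}T\|(1+\mathcal N)g\|^2.$$

*Remark.* The factor $2$ cannot be replaced by a larger constant in our application, since the bound is iterated $\log_2t$ times. Many columns will be described coarsely and few columns finely, as in Smolyak's sparse grids [25]. The nonlinear decoder is analyzed by telescoping, in the manner of regret bounds in online learning [4]. A related passage from axis-parallel lines to a product space is studied in [13].

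*Proof of Theorem 4.* The following lemma describes one stage of the decoder.

**Lemma 3.** *Let $S$ be a finite dimensional subspace of a Hilbert space, equipped with a second norm $|\cdot|$. For integers $|c|\le T$, let $w_c$ be vectors of the Hilbert space, and let $\lambda_c$ be linear functionals on $S$ with*
$$|\lambda_c(p)-\langle w_c,p\rangle|\le\xi|p|.$$
*Let $p_c$ minimize $\|p\|^2-2\lambda_c(p)+|p|^2$ over $S$, and put*
$$w'_c:=w_{c-1}+p_c-p_{c-1},\qquad w_{-T-1}=p_{-T-1}=0.$$
*Then, for every vector $f$ and every $\phi\in S$, the sums $R=\sum_c\|w_c-f\|^2$ and $R'=\sum_c\|w'_c-f\|^2$ satisfy*
$$R'\le(1+2T^{-3})R+\|f-\phi\|^2+2|\phi|^2+CT^{-2}\|f\|^2+CT^4\xi^2.$$

*Proof.* Optimality of $p_c$ gives, for all $p\in S$,
$$2\langle w_c-p_c,p-p_c\rangle\le|p|^2-|p_c|^2+2\xi|p-p_c|.\tag{4.1}$$
This is trivially true for $c=-T-1$ as well. We have the identity
$$\|w'_c-f\|^2-\|w_{c-1}-f\|^2=2\langle w_{c-1}-p_{c-1},p_c-p_{c-1}\rangle+\|p_c-f\|^2-\|p_{c-1}-f\|^2.$$
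Summing it and using (4.1), we find
$$R'\le R+\|p_T-f\|^2-\|w_T-f\|^2+|p_T|^2+2\xi\sum_c|p_c-p_{c-1}|.$$
Also,
$$\|p_T-f\|^2-\|w_T-f\|^2\le2\langle w_T-p_T,\phi-p_T\rangle+\|f-\phi\|^2.$$
Another application of (4.1) gives
$$R'\le R+\|f-\phi\|^2+|\phi|^2+2\xi|\phi|+4\xi\sum_c|p_c|.$$
Taking $p=0$ in (4.1) shows that $|p_c|^2\le\|w_c\|^2+4\xi^2$. The claim follows from $4\xi|p_c|\le T^{-3}|p_c|^2+4T^3\xi^2$. ∎

Condition on $\mathcal C$ and assume $\|g\|=1$. Put $F(x,y):=g((x+y)/\sqrt2)$ and $q(x):=\|g_x\|^2$. The columns of $F$ are $F(x,\cdot)=g_x$, and its rows are $F(\cdot,y)=g_y$. We have $\mathbb Eq=1$ and
$$\operatorname{Ent}(g^2)=\mathbb E_y\operatorname{Ent}(g_y^2)+\mathbb E\,q\log q.\tag{4.2}$$

For $0\le i\le2T$, take a $T^{-1}$-net of the ball of radius $e^{T/2}$ in each subspace of $\mathcal C_{m+i}$. Let $\mathcal F_i$ consist of these nets and $0$. Then $\log|\mathcal F_i|\le CTe^{m+i}$. For $\|f\|^2\le e^T$, let $\phi_i[f]$ be a nearest element of $\mathcal F_i$, with ties broken in a fixed order. Then
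$$\|f-\phi_i[f]\|\le\|f\|,\qquad\sum_{i=0}^{2T}\|f-\phi_i[f]\|^2\le D_m(f;\mathcal C)+2.\tag{4.3}$$

*Step 1: columns.* Let $\ell(x):=\lfloor\log_+q(x)\rfloor$. For integers $b\le T$, put
$$h_b(x,\cdot):=\phi_{b+\ell(x)}[g_x]\quad\text{if }q(x)\le e^T\text{ and }b+\ell(x)\ge0,$$
and $h_b(x,\cdot):=0$ otherwise. Then $\|h_b\|\le2$, and $h_b=0$ for $b<-T$. By (4.3),
$$\sum_{|b|\le T}\|F-h_b\|^2\le T-\mathbb E\,q\log q+\mathbb E_xD_m(g_x;\mathcal C)+3+2\,\mathbb E\big[q\log q\,;\,q>e^T\big].\tag{4.4}$$

For $s\ge1$, split $F$ at degree $s/4$. Using (1.1) with $p=4$ and $\gamma\{q>e^s\}\le e^{-s}$, we get
$$\mathbb E[q\,;\,q>e^s]\le2\|P_{>s/4}g\|^2+2\cdot3^{s/4}e^{-s/2}\le Cs^{-2}\|(1+\mathcal N)g\|^2.$$
So the last term of (4.4) is at most $CT^{-1}\|(1+\mathcal N)g\|^2$.

*Step 2: rows.* Given $\phi_0\in\mathcal F_0,\dots,\phi_i\in\mathcal F_i$, let
$$J_i:=\big\lceil\log_+\max_{j\le i}\phi_j^2\big\rceil.$$
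For $0\le a\le2T$, let $\mathcal A_a$ be the set of all functions $\phi_i1\{i+J_i=a\}$ with $i\le a$. Those with a given $i$ are bounded by $e^{(a-i)/2}$, and there are at most $\exp(CTe^{m+i})$ of them. On the span of $\mathcal A_a$ define the norm
$$|p|_a:=T^{-2}\min\Big\{\sum_j|\theta_j|:\ p=\sum_j\theta_j\alpha_j,\ \alpha_j\in\mathcal A_a\Big\}.$$

For a row $f\ne0$, take $\phi_i=\phi_i[f/\|f\|]$ and put
$$f^{[a]}:=\|f\|\sum_{i\le a}\phi_i1\{i+J_i=a\}.$$
For $f=0$, put $f^{[a]}=0$. Then $|f^{[a]}|_a\le3\|f\|/T$.

At each point, the sequence $i+J_i$ is strictly increasing and omits at most $J_{2T}$ integers of $[0,2T]$. Thus, pointwise,
$$\sum_{a=0}^{2T}(f-f^{[a]})^2\le\sum_{i=0}^{2T}(f-\|f\|\phi_i)^2+f^2\min(J_{2T},2T+1).$$
Since $J_{2T}\le1+\log(1+\sum_i\phi_i^2)$, (1.2) and (4.3) give
$$\sum_{a=0}^{2T}\|f-f^{[a]}\|^2\le\mathcal E_m(f;\mathcal C)+C\|f\|^2\log T.\tag{4.5}$$
The same sum is also at most $CT\|f\|^2$.

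*Step 3: sampling columns.* For $0\le a\le2T$, draw independent Gaussian points $X^a_j$, $1\le j\le n_a:=\lceil T^{20}e^{m+a}\rceil$. For each $y$ and $|c|\le T$, define on the span of $\mathcal A_a$
$$\hat\lambda_{a,c}(p):=\frac1{n_a}\sum_jp(X_j^a)\,h_{c-a}(X_j^a,y)\quad\text{if }c\ge-20\log T,$$
and $\hat\lambda_{a,c}:=0$ otherwise. Let $\xi(y)$ be the largest value of
$$|\hat\lambda_{a,c}(p)-\langle h_{c-a}(\cdot,y),p\rangle|$$
over all $a$, $c$ and $|p|_a\le1$.

In the first case, apply symmetrization and the maximal inequality for Rademacher sums separately for each $i$. The largest squared error over $\mathcal A_a$, averaged over the sample and $y$, is at most
$$\sum_{i\le a}Ce^{a-i}\,Te^{m+i}/n_a\le CT^{-18}.$$
In the second case, $h_{c-a}(\cdot,y)$ is supported in $\{q\ge e^{a-c}\}$, a set of measure at most $e^{c-a}$. The same average is then at most $4e^ae^{c-a}\le4T^{-20}$. Accounting for the factor $T^{-2}$ in $|\cdot|_a$ and summing over $a$ and $c$, we obtain
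$$\mathbb E\xi^2\le CT^{-12}.\tag{4.6}$$

*Step 4: decoding.* In the row $y$, start with $w_c^0:=h_c(\cdot,y)$. For $a=0,\dots,2T$, obtain $(w_c^{a+1})$ from $(w_c^a)$ by Lemma 3, with the norm $|\cdot|_a$ and
$$\lambda_c(p):=\hat\lambda_{a,c}(p)+\langle w_c^a-h_{c-a}(\cdot,y),p\rangle.$$
By induction, $w_c^a-h_{c-a}(\cdot,y)$ is a fixed linear combination of minimizers from earlier stages with indices at most $c$. Also $h_{c-2T-1}=0$. Consequently,
$$\hat F_c(\cdot,y):=w_c^{2T+1}$$
is determined, by a rule independent of $g$, from the sample and the columns
$$h_b(X_j^a,\cdot),\qquad a+b\le c.\tag{4.7}$$
The same induction shows that $\hat F_c=0$ for $c<-20\log T$.

Apply Lemma 3 at stage $a$ with $f=g_y$ and $\phi=f^{[a]}$. The product of all the factors $1+2T^{-3}$ is at most $1+CT^{-2}$. It multiplies quantities whose expectations total at most $CT$. By (4.5) and (4.6),
$$\mathbb E\sum_{|c|\le T}\|F-\hat F_c\|^2\le\sum_{|b|\le T}\|F-h_b\|^2+\mathbb E_y\mathcal E_m(g_y;\mathcal C)+C\log T.$$
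At least $T-20\log T-1$ terms with $c<0$ on the left are equal to one. Subtracting them and using (4.4) and (4.2), we find
$$\mathbb E\sum_{c=0}^T\|F-\hat F_c\|^2+\operatorname{Ent}(g^2)\le2\,\mathbb E_y\mathcal E_m(g_y;\mathcal C)+C\log T+\frac CT\|(1+\mathcal N)g\|^2.\tag{4.8}$$

*Step 5: counting.* It suffices to list the nonzero columns in (4.7). Such a column is specified by $a$, $b$, $j$, the index $i=b+\ell(X_j^a)\ge0$, and an element of $\mathcal F_i$. This takes at most $CTe^{m+i}$ bits. Since $\mathbb Ee^{\ell(X)}\le2$, the expected length of the list is at most $CT^{23}e^{2m+c}$. With probability at least $1-1/T$, its length is at most $CT^{24}e^{2m+c}$.

For $0\le c\le T$, decode every list of at most this length. Replace each square integrable output by its conditional expectation given $(x+y)/\sqrt2$, which does not increase its distance to $F$. Let $\mathcal C'_{2m+c}$ be the union of the lines spanned by the resulting functions. This set does not depend on $g$. Lists that are too long add at most $(T+1)/T$ to (4.8).

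For $a>2m+T$, let $\mathcal C'_a$ be the space of polynomials of degree at most $a/(2m)$. Its dimension is at most $(N+1)^{a/(2m)}\le e^a$. These levels contribute at most
$$\sum_{a>T}(2m/a)^2\|\mathcal Ng\|^2\le4m^2T^{-1}\|\mathcal Ng\|^2.$$
A shift by $C\log T$ levels makes $\mathcal C'$ a code and completes the proof. ∎

## 5. Entropy and sample size: Combining dimension reduction and halving

We can now state and prove the main result.

**Theorem 5.** *For all $n\ge1$ and $0<\varepsilon\le1/2$,*
$$\mathbb H_n(\varepsilon)\le\exp\big(C\sqrt n/\varepsilon^2\big).$$

**Corollary 1.** *Let $0<\varepsilon,\delta\le1/2$. From*
$$\exp\big(C\sqrt n/\varepsilon^2\big)+C\varepsilon^{-2}\log(1/\delta)$$
*examples with Gaussian marginal and arbitrary labels, one can find a convex set $\hat K$ such that, with probability at least $1-\delta$,*
$$\mathbb P\{1_{\hat K}(X)\ne Y\}\le\inf_{K\text{ convex}}\mathbb P\{1_K(X)\ne Y\}+\varepsilon.$$
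*For each fixed $\varepsilon\le\varepsilon_0$ and $\delta=1/3$, the sample complexity of both the noiseless and the agnostic problem is $2^{\Theta(\sqrt n)}$.*

*Proof.* Minimize the empirical error over an $\varepsilon/2$-net. By Hoeffding's inequality and the union bound, $C\varepsilon^{-2}(\mathbb H_n(\varepsilon/2)+\log(1/\delta))$ examples suffice. The lower bound is that of Theorem 1. ∎

*Proof of Theorem 5.* We first combine Theorems 3 and 4.

**Proposition 2.** *There are absolute constants $\alpha,\beta$ with the following property. If $t\ge2$ is a power of two, $L\ge1$ is an integer and $N\le e^{Lt/2}$, then some code $\mathcal C$ in dimension $N$ satisfies*
$$\mathcal E_{Lt}(g;\mathcal C)\le\alpha Lt\|g\|^2+\beta\frac tLU_t(g)\tag{5.1}$$
*for all $g$ with $U_t(g)<\infty$.*

*Proof.* We argue by induction on $t$, for all $L$ and $N$ at once, with constants $\alpha_t,\beta_t$ that will be shown to stay bounded.

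Let $t=2$. For $a\ge2L$, apply Theorem 3 with $2\sqrt a$ in place of $L$. Since $N\le e^{a/2}$, this gives at most $\exp(Ce^a)$ subspaces $V$ of dimension at most $e^{\sqrt a}$. Let $\mathcal C_a$ be the union of the spaces of polynomials of degree at most $\sqrt a/2$ on these subspaces. Each such space has dimension at most $e^a$.

By (3.1) and Proposition 1, $\operatorname{dist}^2(g,\mathcal C_a)\le Ca^{-2}U_2(g)$. Moreover,
$$\operatorname{Ent}(g^2)\le2\|g\|\,\|\mathcal Ng\|\le2L\|g\|^2+2U_2(g)/L.$$
After a bounded shift, (5.1) holds with absolute constants $\alpha_2,\beta_2$. We are free to increase $\beta_2$.

Now let $t\ge4$. Suppose first that $N\le e^{Lt/4}$. Apply the induction hypothesis, then Theorem 4 with $m=Lt/2$ and $T=(Lt)^4$. By Proposition 1(i) and (iii), we obtain a code with
$$\mathcal E_{Lt}(g)\le\alpha'Lt\|g\|^2+\beta'\frac tLU_t(g),\qquad\alpha':=\alpha_{t/2}+\frac{C\log t}t,\quad\beta':=\beta_{t/2}+\frac Ct.\tag{5.2}$$

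Suppose next that only $N\le e^{Lt/2}$. Theorem 3 provides a family $\mathcal V$ with
$$\log|\mathcal V|\le CLt\,e^{3Lt/4}\le Ce^{Lt}.$$
On each $V\in\mathcal V$, use the code (5.2) with parameter $L$. On $\mathbb R^N$, use the code (5.2) with parameter $24L$. Both choices meet the dimension requirement of (5.2).

At level $a\ge Lt$, take all spaces
$$S+(I-E_V)S',$$
where $V\in\mathcal V$, $S$ belongs to level $a$ of the code on $V$, and $S'$ belongs to level $a$ of the code on $\mathbb R^N$. A bounded shift makes this a code.

Given $g$, choose $V$ as in Theorem 3, and write $g=v+u$ with $v=E_Vg$. The approximation errors of the two summands are orthogonal. Hence, for the respective codes,
$$D_{Lt}(g)\le D_{Lt}(v)+D_{24Lt}(u)+24Lt\|u\|^2+C\|g\|^2.\tag{5.3}$$

The entropy splits in a similar way:
$$\operatorname{Ent}(g^2)\le\operatorname{Ent}(v^2)+\operatorname{Ent}(u^2)+4\|u\|^2.\tag{5.4}$$
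To see this, assume $\|g\|=1$ and let $\Phi(s)=s^2\log s^2$. Since $\Phi''(s)=2\log s^2+6$,
$$\Phi(v+u)\le\Phi(v)+\Phi'(v)u+u^2\big(3+\log(2v^2+2u^2)\big).$$
The first term has mean at most $\operatorname{Ent}(v^2)$, as $\|v\|\le1$. The second has mean zero, as $E_Vu=0$. Applying (1.2) to the third proves (5.4).

Combining (5.2), (5.3) and (5.4), we get
$$\mathcal E_{Lt}(g)\le(\alpha'Lt+C)\|g\|^2+\beta'\frac tL\Big(U_t(v)+\frac{U_t(u)}{24}\Big)+24(\alpha'+1)Lt\|u\|^2.$$
Suppose that
$$\beta'\ge24^2C_*(\alpha'+1).\tag{5.5}$$
By (3.1), the last term is then at most
$$\frac{\beta't}{24L}\big(U_t(u)+t^{-4}U_t(g)\big).$$
Proposition 1(iv) gives $U_t(v)+U_t(u)/12\le U_t(g)$. Thus (5.1) holds with
$$\alpha_t=\alpha_{t/2}+\frac{C\log t}t,\qquad\beta_t=\Big(\beta_{t/2}+\frac Ct\Big)(1+t^{-4}).$$

As $t$ runs through the powers of two, $\alpha_t$ is bounded by an absolute constant $\alpha$ that does not depend on $\beta_2$. Choose $\beta_2\ge24^2C_*(\alpha+1)$. Then (5.5) holds at every step, and $\beta_t$ is bounded as well. ∎

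Let $t$ be the smallest power of two with $t\ge\sqrt n/\varepsilon^2$. Then $t\ge4\sqrt n$, so $n\le e^{t/2}$. We will cover the indicators of convex sets by $\exp(e^{Ct})$ balls of radius $C\sqrt\varepsilon$ in $L_2(\gamma)$.

Suppose first that $\varepsilon<n^{-1/4}$, so that $t\ge n$. For nonempty convex $K$, let $\varphi=(1-\sqrt t\operatorname{dist}(\cdot,K))_+$. By (1.3),
$$\|\varphi-1_K\|^2\le4\varepsilon,\qquad\|P_{>t}\varphi\|^2\le\|\nabla\varphi\|^2/t\le4\varepsilon.$$
The polynomials of degree at most $t$ form a space of dimension $\binom{n+t}t\le4^t$. A $\sqrt\varepsilon$-net of its unit ball gives the required cover.

Now let $\varepsilon\ge n^{-1/4}$, and let $\mathcal G$ be the set of functions $g_K$ from Theorem 2. Fix $\delta\ge\sqrt\varepsilon$ and $g_0\in\mathcal G$. Consider a finite $\delta$-separated subset of $\mathcal G$ lying within distance $2\delta$ of $g_0$. The map $g\mapsto(g-g_0)/\delta$ turns it into a $1$-separated set $\mathcal P$. By Theorem 2, every $f\in\mathcal P$ satisfies $\|f\|\le2$ and $U_t(f)\le C$.

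Proposition 2 with $L=1$ gives
$$\sum_{a\ge t}\mathbb E\,\frac1{|\mathcal P|}\sum_{f\in\mathcal P}\operatorname{dist}^2(f,\mathcal C_a)\le Ct.$$
For some $a\le Ct$ and some realization of the code, the average over $\mathcal P$ is at most $1/32$. At least half of $\mathcal P$ then lies within $1/4$ of $\mathcal C_a$. The corresponding approximants are $1/2$-separated and have norm at most $3$. Each subspace of $\mathcal C_a$ contains at most $13^{e^a}$ of them. Therefore
$$\log|\mathcal P|\le Ce^a\le e^{Ct}.$$

Thus the part of $\mathcal G$ within $2\delta$ of any of its points has a $\delta$-net in $\mathcal G$ of size $\exp(e^{Ct})$. The diameter of $\mathcal G$ is at most one. Refining successively with $\delta=1/2,1/4,\dots$ gives a $2\sqrt\varepsilon$-net of $\mathcal G$ whose size has logarithm at most
$$\log_2(1/\varepsilon)\,e^{Ct}\le e^{(C+1)t}.$$
Since $\|g_K-1_K\|\le C\sqrt\varepsilon$, this is again the required cover.

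In both cases, choose a convex set from each ball that contains the indicator of one. These sets form a $C\varepsilon$-net for the distance $\gamma(K\triangle K')=\|1_K-1_{K'}\|^2$. Replacing $\varepsilon$ by $\varepsilon/C$ completes the proof. ∎
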